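\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{corollary}{Corollary}[subsection]
\newtheorem{definition}{Definition}[subsection]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}

\title{Ricci curvature and the developing map in conformal geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Liouville theorem for closed locally conformally flat manifolds: if the Ricci tensor has at least one nonnegative eigenvalue at every point, then the developing map is injective, unless the manifold is covered by $\Hh^{n-1}\times\R$. The theorem of Schoen and Yau assumes nonnegative scalar curvature. We give two applications. First, every flat conformal structure on a closed manifold contains a metric of negative Ricci curvature, unless it is uniformized by a convex cocompact group or is conformally covered by $\R^n$ or $\Hh^{n-1}\times\R$. Second, every convex positivity condition on the Schouten tensor yields a handle decomposition of the hyperbolic filling with the optimal bound on the indices, and hence the optimal vanishing range for homotopy groups. The proof is a mountain pass argument for a two-point function and does not use the positive mass theorem.
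\end{abstract}

\maketitle

\section{Introduction}

Since the work of Schoen and Yau \cite{SY88}, curvature conditions on locally conformally flat manifolds have been turned into topology in two steps. One shows that the developing map is injective, and one estimates the Hausdorff dimension of the complement of its image. Liu, Ma, Qing and Zhong \cite{LMQZ} carried out the second step for the intermediate Schouten curvature by nonlinear potential theory; see \cite{CHY,Gon05} for the $\sigma_k$-curvatures. For the first step, the only pointwise condition known to us is nonnegative scalar curvature. In this paper we replace both steps by Morse theory and obtain sharp conclusions in each. Throughout, $n\ge3$, and closed manifolds are connected.

\subsection{The Liouville theorem and applications}

Let $(M^n,g)$ be locally conformally flat. Its universal cover admits a conformal immersion $\Phi:\tilde M\to\Sp^n$, the developing map, which is unique up to a M\"obius transformation. It is equivariant under a homomorphism from $\pi_1(M)$ onto a group $\Gamma$ of M\"obius transformations, the holonomy group. In general $\Phi$ is not injective and $\Gamma$ is not discrete. Our main result is the following.

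\begin{theorem}\label{Thm:liouville}
Let $(M^n,g)$ be a closed locally conformally flat manifold. Suppose that the largest eigenvalue of the Ricci tensor is nonnegative at every point. Then the developing map is injective, unless $\tilde M$ is homothetic to $\Hh^{n-1}\times\R$.
\end{theorem}

The exception does occur, since $\Hh^{n-1}\times\R$ develops onto $\Sp^n\setminus\Sp^{n-2}$ with infinitely many sheets. For nonnegative scalar curvature, injectivity is the theorem of Schoen and Yau \cite{SY88}, who used Green functions and the positive mass theorem. The case of complete manifolds was finished in \cite{LUY,CL}. We treat only closed manifolds, but the scalar curvature is allowed to be negative everywhere.

To describe the applications, we regard $\Gamma$ as a group of isometries of $\Hh^{n+1}$.

\begin{definition}\label{Def:filling}
We say that $(M^n,g)$ has a hyperbolic filling of index at most $m$ if the following hold.
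\begin{itemize}
\item $\Phi$ is injective, and $\Omega=\Phi(\tilde M)$ is the domain of discontinuity of $\Gamma$.
\item $\Gamma$ is convex cocompact, that is, $(\Hh^{n+1}\cup\Omega)/\Gamma$ is compact.
\item For each torsion-free subgroup $\Gamma_0\subset\Gamma$ of finite index, the manifold $\overline W=(\Hh^{n+1}\cup\Omega)/\Gamma_0$ is built from handles of index at most $m$.
\end{itemize}
\end{definition}

Such subgroups exist by Selberg's lemma, and $\partial\overline W$ is a finite cover of $M$. The first application has no curvature assumption.

\begin{theorem}\label{Thm:trichotomy}
Let $(M^n,g)$ be any closed locally conformally flat manifold. Then at least one of the following holds.
\begin{enumerate}
\item $g$ is conformal to a smooth metric of negative Ricci curvature.
\item $g$ is conformal to a metric covered by $\R^n$ or by $\Hh^{n-1}\times\R$.
\item $(M,g)$ has a hyperbolic filling of index at most $n-2$.
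\end{enumerate}
\end{theorem}

So the structures with nondiscrete holonomy, or with non-injective developing map, all contain metrics of negative Ricci curvature, apart from the products in (2). By \cite{GV03} they then carry canonical metrics with $\det(-Ric)=1$. For Kleinian manifolds of critical exponent greater than $n-2$, negative Ricci curvature comes from Nayatani's construction \cite{Nay97}, which requires a discrete group.

The second application concerns the Schouten tensor
$$
A=\frac1{n-2}\Big(Ric-\frac{R}{2(n-1)}\,g\Big),
$$
whose eigenvalues we write as $\lambda_1\le\dots\le\lambda_n$. For $1\le q\le n-1$ put
\begin{equation}\label{Equ:Gq}
G_q=(n-q)\sum_{i\le q}\lambda_i+q\sum_{i>q}\lambda_i .
\end{equation}
For $q\le n/2$ this is the least eigenvalue of the curvature term in the Bochner formula on $q$-forms \cite{Nay97,GLW05,LMQZ}. We use the whole range of $q$. The condition $G_q\ge0$ becomes weaker as $q$ increases. At one end $G_1$ is the smallest eigenvalue of $Ric$, in the middle $G_{n/2}$ is a positive multiple of $R$, and at the other end $G_{n-1}$ is the largest eigenvalue of $Ric$. The product $\Hh^q\times\Sp^{n-q}$, where $\Hh^1=\R$, has Schouten eigenvalues $\frac12\ee_q$ with
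$$
\ee_q=(\underbrace{-1,\dots,-1}_{q},1,\dots,1),\qquad G_q(\ee_q)=0 .
$$

\begin{theorem}\label{Thm:handles}
Let $(M^n,g)$ be a closed locally conformally flat manifold with $G_q\ge0$ for some $1\le q\le n-1$. Then $(M,g)$ has a hyperbolic filling of index at most $q-1$, unless $\tilde M$ is flat or homothetic to the universal cover of $\Hh^q\times\Sp^{n-q}$.
\end{theorem}

Under this hypothesis with $q\le n/2$, the Bochner formula controls Betti numbers \cite{Nay97,GLW05,GW07}. Theorem \ref{Thm:handles} also controls homotopy groups, integral homology and the dimension of the fundamental group (Corollary \ref{Cor:topology}). For positive scalar curvature, convex cocompactness is due to Izeki \cite{Ize02}; see \cite{Deng} for recent consequences.

The curvatures $G_q$ account for all convex conditions. Let $\mathcal C\subset\R^n$ be an open convex symmetric cone with
\begin{equation}\label{Equ:cone}
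(0,\infty)^n\subset\mathcal C\subset\{\lambda_1+\dots+\lambda_n>0\},
\end{equation}
and let $q(\mathcal C)$ be the least $q$ with $\ee_q\notin\mathcal C$.

\begin{theorem}\label{Thm:cones}
Let $(M^n,g)$ be a closed locally conformally flat manifold whose Schouten eigenvalues lie in $\mathcal C$. Then it has a hyperbolic filling of index at most $q(\mathcal C)-1$, and $\pi_j(M)=0$ for $2\le j\le n-q(\mathcal C)$. Both bounds are optimal for every $\mathcal C$.
\end{theorem}

For example, $\sigma_1(A)>0$ and $\sigma_2(A)>0$ give $\pi_j(M)=0$ for $2\le j\le\frac{n+\sqrt n}2$. The Hausdorff dimension estimate of \cite{CHY} gives $2\le j\le\frac n2+1$. The threshold set by the products $\Hh^q\times\Sp^{n-q}$ was recently proved to bound the dimension of smooth singular sets of constant $\sigma_k$-curvature metrics \cite{LLM}. Here it bounds the topological dimension of limit sets, which are usually fractal.

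\subsection{The two-point function and its mountain passes}

Write $\Phi^*g_{\Sp}=v^2g$ on $\tilde M$, and consider on $\tilde M\times\tilde M$ the function
\begin{equation}\label{Equ:Q}
Q(x,y)=\frac{|\Phi(x)-\Phi(y)|^2}{2v(x)v(y)},
\end{equation}
where $|\cdot|$ is the norm of $\R^{n+1}$. If $\Phi$ is not injective, then $Q$ has a zero off the diagonal, and there is a mountain pass between this zero and the diagonal. A mountain pass has Morse index at most one. We show that a positive Ricci eigenvalue at each of $x$ and $y$ forces the index to be at least two. For Theorem \ref{Thm:handles} we then build from $v$ a partially convex function on $\Hh^{n+1}$.

The argument is a relative of Frankel's second variation argument \cite{Fra61}. Indeed $\log Q$ is, up to a constant, the renormalized length of the hyperbolic geodesic from $\Phi(x)$ to $\Phi(y)$. It was suggested by Gromov's observation that sufficiently convex immersed hypersurfaces of Euclidean space bound immersed domains \cite{Gro91}, read through Epstein's correspondence between conformal metrics and hypersurfaces of hyperbolic space \cite{Eps86,EGM09}. Index bounds for mountain passes without compactness go back to \cite{FG92}; we prove what we need directly. The passage from partial convexity to topology is that of Sha \cite{Sha86} and Wu \cite{Wu87}; see also \cite{Xiong}.

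\subsection{Organization}

In Section \ref{Sec:cones} we introduce open cones $\U_q$ and reduce the condition $G_q\ge0$ to them. In Section \ref{Sec:two-point} we study $Q$ and prove Theorem \ref{Thm:liouville}. In Section \ref{Sec:applications} we prove Theorems \ref{Thm:handles} and \ref{Thm:trichotomy}. Section \ref{Sec:topology} contains the topological consequences and the proof of Theorem \ref{Thm:cones}.

\section{Intermediate positivity of the Schouten curvature}\label{Sec:cones}

We say that a symmetric tensor lies in a symmetric subset of $\R^n$ if its vector of eigenvalues does. A quadratic form is \emph{$q$-positive} if its trace on every $q$-dimensional subspace is positive, or equivalently if its $q$ smallest eigenvalues have positive sum. The $q$-positive forms make up an open convex cone, which is preserved by adding nonnegative forms.

\subsection{Comparison of cones}

Let $\lambda_1\le\dots\le\lambda_n$ with $\lambda_n>0$. For $s\ge\lambda_n$ put
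$$
\kappa_i(s)=\frac{s+\lambda_i}{s-\lambda_i}\in(-1,+\infty],
$$
so that $\kappa_1(s)\le\dots\le\kappa_n(s)$. For $1\le q\le n-1$ define the symmetric cone
\begin{equation}\label{Equ:Uq}
\U_q=\{\lambda:\ \lambda_n>0\text{ and }\kappa_1(s)+\dots+\kappa_q(s)>0\text{ for all }s\ge\lambda_n\}.
\end{equation}

\begin{lemma}\label{Lem:cones}\quad
\begin{enumerate}
\item $\U_q$ is open, and $\U_q\subset\U_{n-1}$.
\item If $G_q(\lambda)\ge0$, then either $\lambda\in\U_q$ or $\lambda=\mu\ee_q$ for some $\mu\ge0$. In particular $G_q(\lambda)>0$ implies $\lambda\in\U_q$.
\item If $\mathcal C$ is as in \eqref{Equ:cone} and $\ee_q\notin\mathcal C$, then $G_q>0$ on $\mathcal C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $s=\lambda_n/t$. Then $\kappa_i=(\lambda_n+t\lambda_i)/(\lambda_n-t\lambda_i)$ is a continuous function, with values in $(-1,+\infty]$, of $(\lambda,t)\in\{\lambda_n>0\}\times[0,1]$. It equals $1$ at $t=0$. Openness follows from the compactness of $[0,1]$. If $\lambda\in\U_q$, then $\kappa_i(s)>0$ for $i\ge q$, which gives the inclusion.

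(2) Let $a$ be the mean of $\lambda_1,\dots,\lambda_q$, and $b$ the mean of the other entries. Then $G_q=q(n-q)(a+b)$. If $G_q\ge0$ and $\lambda\ne0$, then $\lambda_n>0$. For $s\ge\lambda_n$ we have
$$
\kappa_i(s)-\frac{s+\lambda_i}{2s}=\frac{(s+\lambda_i)^2}{2s(s-\lambda_i)}\ge0,
$$
and therefore
$$
\sum_{i\le q}\kappa_i(s)\ge\frac{q(s+a)}{2s}\ge\frac{q(s-b)}{2s}\ge0 .
$$
If the sum vanishes, then $\lambda_i=-s$ for $i\le q$ and $b=s$. That is, $\lambda=s\ee_q$.

(3) Let $\lambda\in\mathcal C$. Averaging over permutations shows that $(a,\dots,a,b,\dots,b)\in\mathcal C$, and so $b>0$. The cone $\mathcal C$ is preserved by adding vectors with nonnegative entries. Hence $a\le-b$ would imply $b\ee_q\in\mathcal C$.
\end{proof}

\subsection{The borderline case}

Recall that for a positive function $\psi$,
\begin{equation}\label{Equ:change}
A[\psi^{-2}g]=A[g]+\frac{\nabla^2\psi}{\psi}-\frac{|\nabla\psi|^2}{2\psi^2}\,g .
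\end{equation}
In the next statement we allow $C^2$ conformal factors, which will be needed in Section \ref{Subsec:ricci}.

\begin{proposition}\label{Prop:borderline}
Let $g$ be a positive $C^2$ multiple of a smooth locally conformally flat metric on a closed manifold $M$. Suppose that $G_q\ge0$. Then one of the following holds.
\begin{itemize}
\item[(a)] $g$ is conformal to a smooth metric with $A\in\U_q$ everywhere.
\item[(b)] The eigenvalues of $A$ are $\mu\ee_q$ for a continuous function $\mu\ge0$.
\end{itemize}
In case (b), if $g$ is smooth on $\{\mu>0\}$, then $\tilde M$ is flat or homothetic to the universal cover of $\Hh^q\times\Sp^{n-q}$.
\end{proposition}

\begin{proof}
{\bf Step 1}: Suppose that (b) fails. By Lemma \ref{Lem:cones}, $A\in\U_q$ on the closure of some small ball $V$. Choose a smooth function $h$ with no critical point outside $V$; for instance, move the critical points of a Morse function into $V$ by a diffeomorphism. Put $\psi=e^{Nh}$ and $g_\varepsilon=(1+\varepsilon\psi)^{-2}g$. By \eqref{Equ:change},
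$$
A[g_\varepsilon]=A+\varepsilon N\psi\,(N\,dh\otimes dh+\nabla^2h)+O(\varepsilon^2).
$$
The function $G_q$ is Lipschitz on symmetric matrices. Moreover $G_q(S+E)\ge G_q(S)+\operatorname{tr}E$ for $E\ge0$, because adding $E$ lowers no ordered eigenvalue and the coefficients in \eqref{Equ:Gq} are at least $1$. Computing eigenvalues with respect to $g$, we get
$$
G_q(A[g_\varepsilon])\ge\varepsilon N\psi\,(N|dh|^2-C)-O(\varepsilon^2).
$$
This is positive on $M\setminus V$ if $N$ is large and then $\varepsilon$ is small. For small $\varepsilon$ we still have $A[g_\varepsilon]\in\U_q$ on $\overline V$. So $A[g_\varepsilon]\in\U_q$ everywhere, and we obtain (a) by approximating the conformal factor in $C^2$.

\smallskip
\noindent{\bf Step 2}: Assume (b), and that $g$ is smooth on $\{\mu>0\}$. If $\mu\equiv0$, then $g$ is scalar flat, hence smooth, and it is flat. Otherwise, on $\{\mu>0\}$ the tensor $A$ has two smooth eigenbundles, and it is a Codazzi tensor. Let $Y,Z$ be sections of one eigenbundle and $N$ a section of the other. The equation $(\nabla_NA)(Y,Z)=(\nabla_YA)(N,Z)$ reads
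\begin{equation}\label{Equ:codazzi}
\langle\nabla_YZ,N\rangle=\frac{N(\mu)}{2\mu}\langle Y,Z\rangle .
\end{equation}
If $Y,Z$ are orthonormal, the equation $(\nabla_YA)(Z,Z)=(\nabla_ZA)(Y,Z)$ gives $Y(\mu)=0$. So $d\mu$ vanishes on each eigenbundle of rank at least two.

Suppose that one eigenbundle has rank one, with local unit section $e$. The other has rank $n-1\ge2$. By \eqref{Equ:codazzi}, $\nabla_ee=0$, and $\nabla_Ye=(e(f)/f)\,Y$ for $Y\perp e$, where $f=\mu^{-1/2}$. The planes containing $e$ have sectional curvature $\mu-\mu=0$. So the Riccati equation gives $f''=0$ along the integral curves of $e$. Then $\mu$ stays away from zero on bounded intervals, so these curves are defined for all time. A positive affine function on $\R$ is constant, and thus $e(\mu)=0$.

In all cases $\mu$ is locally constant on $\{\mu>0\}$, hence constant on $M$. By \eqref{Equ:codazzi} both eigenbundles are parallel. The de Rham theorem splits $\tilde M$ into factors of dimensions $q$ and $n-q$, with sectional curvatures $-2\mu$ and $2\mu$.
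\end{proof}

\section{The two-point function and the developing map}\label{Sec:two-point}

In this section $(M,g)$ is smooth, closed and locally conformally flat. We give $Y=\tilde M\times\tilde M$ the product metric.

\subsection{The Hessian of the two-point function}

A M\"obius transformation $\gamma$ of $\Sp^n$ satisfies
$$
|\gamma a-\gamma b|^2=|\gamma'(a)|\,|\gamma'(b)|\,|a-b|^2,
$$
and replacing $\Phi$ by $\gamma\circ\Phi$ multiplies $v$ by $|\gamma'|\circ\Phi$. So the smooth function $Q\ge0$ in \eqref{Equ:Q} does not depend on the choice of $\Phi$. In particular it is invariant under the diagonal action of $\pi_1(M)$.

\begin{lemma}\label{Lem:hessian}
At every point $(x,y)$ with $Q>0$ we have
\begin{equation}\label{Equ:xx}
\nabla_x^2Q=-QA_x+\frac{|\nabla_xQ|^2}{2Q}\,g,\qquad
\nabla_y^2Q=-QA_y+\frac{|\nabla_yQ|^2}{2Q}\,g,
\end{equation}
and there is a linear isometry $O:T_x\tilde M\to T_y\tilde M$ such that
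\begin{equation}\label{Equ:xy}
\nabla_x\nabla_yQ(\xi,\eta)=-\langle O\xi,\eta\rangle+\frac{d_xQ(\xi)\,d_yQ(\eta)}{Q}.
\end{equation}
\end{lemma}

\begin{proof}
For fixed $y$, the metric $Q(\cdot,y)^{-2}g$ is a constant multiple of the pullback of $|a-\Phi(y)|^{-4}g_{\Sp}$, which is flat. So \eqref{Equ:xx} follows from \eqref{Equ:change}.

For \eqref{Equ:xy}, normalize $\Phi$ so that $\Phi(y)=-\Phi(x)$ at the given point. There $Q=2/(v(x)v(y))$. In general
$$
\log Q=\log(1-\Phi(x)\cdot\Phi(y))-\log v(x)-\log v(y).
$$
Hence at the given point
$$
\nabla_x\nabla_y\log Q(\xi,\eta)=-\tfrac12\,d\Phi(\xi)\cdot d\Phi(\eta)
=-\frac1Q\,\frac{d\Phi(\xi)}{v(x)}\cdot\frac{d\Phi(\eta)}{v(y)} .
$$
The maps $d\Phi/v$ at $x$ and at $y$ are isometries onto the same hyperplane $\Phi(x)^\perp$. This proves \eqref{Equ:xy}.
\end{proof}

\subsection{The key estimate of the index}

By Lemma \ref{Lem:hessian},
\begin{equation}\label{Equ:H}
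-\nabla^2Q\big((\xi,\eta),(\xi,\eta)\big)=QA_x(\xi,\xi)+QA_y(\eta,\eta)+2\langle O\xi,\eta\rangle
\end{equation}
up to a quadratic form of norm at most $C(n)|\nabla Q|^2/Q$. The curvature assumption enters through the following lemma.

\begin{lemma}\label{Lem:index}
Let $S,T$ be symmetric $n\times n$ matrices in $\U_{n-1}$. Then the quadratic form
$$
H(\xi,\eta)=\xi\cdot S\xi+\eta\cdot T\eta+2\,\xi\cdot\eta
$$
on $\R^{2n}$ has at least two positive eigenvalues.
\end{lemma}

\begin{proof}
Let $\sigma,\tau>0$ be the largest eigenvalues of $S$ and $T$. Replacing $S$ by $S-\varepsilon I$ lowers $H$ and, for small $\varepsilon$, keeps $S$ in $\U_{n-1}$. So we may assume that $\sigma\tau\ne1$. The substitution $(\xi,\eta)\mapsto(t\xi,\eta/t)$ replaces $(S,T)$ by $(t^2S,t^{-2}T)$. So we may also assume that $\sigma=\tau$.

Suppose that $\sigma>1$. Let $e,f$ be unit eigenvectors of $S,T$ for this eigenvalue. Then
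$$
H(\alpha e,\beta f)\ge\sigma(\alpha^2+\beta^2)-2|\alpha\beta|,
$$
so $H$ is positive definite on a two-plane.

Suppose that $\sigma<1$, and put $N=(I-S)^{-1}+(I-T)^{-1}$. Then
$$
2(N-I)=(I+S)(I-S)^{-1}+(I+T)(I-T)^{-1}.
$$
Both terms on the right are $(n-1)$-positive, by \eqref{Equ:Uq} with $s=1$. Hence so is $N-I$, and $N$ has at least two eigenvalues greater than $1$. For $\xi=(I-S)^{-1}z$ and $\eta=(I-T)^{-1}z$ we compute
$$
H(\xi,\eta)=|\xi+\eta|^2-\xi\cdot(I-S)\xi-\eta\cdot(I-T)\eta=|Nz|^2-z\cdot Nz .
$$
This is positive definite on the span of the two corresponding eigenvectors of $N$.
\end{proof}

\subsection{Injectivity of the developing map}

The quotient of $Y$ by $\pi_1(M)$ is not compact in general, so a mountain pass value need not be attained. We therefore work with almost critical points.

\begin{theorem}\label{Thm:injective}
If $A\in\U_{n-1}$ everywhere on $M$, then $\Phi$ is injective.
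\end{theorem}

\begin{proof}
Suppose that $\Phi(x_0)=\Phi(x_1)$ with $x_0\ne x_1$. Put $z_0=(x_0,x_0)$ and $z_1=(x_0,x_1)$, so that $Q(z_0)=Q(z_1)=0$. Define
$$
c=\inf_\gamma\max_\gamma Q,
$$
where $\gamma$ runs over the paths in $Y$ from $z_0$ to $z_1$. Since $M$ is compact, there is $r_0>0$ such that $\Phi$ is injective on every ball of radius $2r_0$. By invariance and compactness, $Q$ has a positive lower bound on $\{d(x,y)=r_0\}$. Every $\gamma$ meets this set, so $0<c<\infty$. By the definition of $c$, the points $z_0$ and $z_1$ lie in different components of the open set $\{Q<c\}$. We show that they lie in the same one.

For $\theta>0$, call $w\in Y$ \emph{$\theta$-critical} if
$$
c\le Q(w)\le c+\theta^2\quad\text{and}\quad|\nabla Q(w)|\le\theta .
$$
The constants below are independent of $w$ and of $\theta$, and $\theta$ is taken sufficiently small.

\smallskip
\noindent{\bf Step 1}: There are $\delta,r\in(0,1)$ with the following property. For each $\theta$-critical point $w$ there is a two-plane $P\subset T_wY$ such that $F=Q\circ\exp_w$ satisfies
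\begin{equation}\label{Equ:concave}
|DF|\le1,\qquad D^2F(e,e)\le-\delta|e|^2\ \text{ for }e\in P,
\end{equation}
on the ball $\{|\zeta|\le r\}$ in $T_wY$.

Let $Z=\{c/2\le Q\le2c,\ |\nabla Q|\le1\}$. By Lemma \ref{Lem:hessian}, $\nabla^2Q$ is bounded on $Z$. Every component of $\nabla^3Q$ involves at least two derivatives in the same factor, and derivatives in different factors commute. So differentiating \eqref{Equ:xx} bounds $\nabla^3Q$ on $Z$. The bound on $\nabla^2Q$ shows that a ball of fixed radius about $w$ lies in $Z$. The curvature of $Y$ and its derivatives are bounded, so $F$ has uniformly bounded derivatives up to order three on a ball of fixed radius.

The tensors $QA_x$ and $QA_y$, for $(x,y)\in Z$, range over a compact subset of $\U_{n-1}$. By Lemma \ref{Lem:index}, the second largest eigenvalue of the right side of \eqref{Equ:H} is at least $3\delta$ on $Z$, for some $\delta\in(0,1)$. For small $\theta$ it follows that $D^2F(0)=\nabla^2Q(w)\le-2\delta$ on a two-plane $P$. Now \eqref{Equ:concave} holds for a small $r$.

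\smallskip
\noindent{\bf Step 2}: Put $\varrho=\delta r^2/16$, and let $w$ be $\theta$-critical. We claim that $B(w,\varrho)\cap\{Q<c\}$ is contained in a single component $\mathcal K(w)$ of $\{Q<c\}$, and that it contains a point at distance at most $2\theta/\sqrt\delta$ from $w$.

Write $\zeta=(\zeta',\zeta'')\in P\oplus P^\perp$, and let
$$
\mathcal T=\{|\zeta'|=r/2,\ |\zeta''|\le\varrho\}.
$$
This set is connected, because $\dim P=2$. By \eqref{Equ:concave}, on $\mathcal T$ we have
$$
F\le c+\theta^2+\frac{\theta r}2-\frac{\delta r^2}8+\varrho<c .
$$
Suppose that $|\zeta|<\varrho$ and $F(\zeta)<c$. Choose a unit vector $e\in P$ with $DF(\zeta)e\le0$. By concavity, $F$ does not increase along the ray $\zeta+te$ until the ray reaches $\mathcal T$. So $\exp_w\zeta$ lies in the component of $\{Q<c\}$ that contains $\exp_w\mathcal T$. This proves the first assertion. For the second, choose a unit vector $e\in P$ with $DF(0)e\le0$. At $t=2\theta/\sqrt\delta$ we have $F(te)\le c+\theta^2-\delta t^2/2<c$.

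We now fix $\theta$ so small that also $3\theta+2\theta/\sqrt\delta<\varrho$. Then, for $\theta$-critical points $w$ and $w'$,
\begin{equation}\label{Equ:same}
d(w,w')\le3\theta\quad\Longrightarrow\quad\mathcal K(w)=\mathcal K(w').
\end{equation}

\smallskip
\noindent{\bf Step 3}: Take a path from $z_0$ to $z_1$ on which $Q<c+\theta^2$. Let $\chi:Y\to[0,1]$ be smooth, with $\chi=1$ where $|\nabla Q|\ge\theta$ and $\chi=0$ where $|\nabla Q|\le\theta/2$. The vector field $-\chi\nabla Q/|\nabla Q|$ has length at most one, so it is complete. It vanishes at $z_0$ and $z_1$. Move the path by its flow for time $\theta$, and call the result $\gamma$.

Let $z$ be a point of $\gamma$ with $Q(z)\ge c$. The trajectory that ends at $z$ lies in $\{c\le Q<c+\theta^2\}$. It contains a point with $|\nabla Q|<\theta$, for otherwise $Q$ would have dropped by at least $\theta^2$. So there is a $\theta$-critical point $w$ with $d(z,w)\le\theta$. We label $z$ by $\mathcal K(w)$, which by \eqref{Equ:same} does not depend on the choice of $w$. We label each point of $\gamma$ with $Q<c$ by the component of $\{Q<c\}$ that contains it.

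The label is locally constant along $\gamma$. This is clear near a point with $Q<c$. Let $z,w$ be as above, and let $z'$ be a point of $\gamma$ with $d(z,z')<\theta$. If $Q(z')<c$, then $z'\in B(w,\varrho)$, so its label is $\mathcal K(w)$. If $Q(z')\ge c$, its label is $\mathcal K(w)$ by \eqref{Equ:same}. Hence $z_0$ and $z_1$ have the same label, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:liouville}]
The hypothesis says that $G_{n-1}\ge0$. Apply Proposition \ref{Prop:borderline}. In case (a) we use Theorem \ref{Thm:injective}, since $\Phi$ depends only on the conformal class. In case (b), $\tilde M$ is either $\R^n$, whose developing map is injective, or homothetic to $\Hh^{n-1}\times\R$.
\end{proof}

\section{Applications in conformal geometry}\label{Sec:applications}

\subsection{Hyperbolic fillings}

We use the hyperboloid model
$$
\Hh^{n+1}=\{p=(p_0,\vec p\,):\ p_0^2-|\vec p\,|^2=1,\ p_0>0\},\qquad o=(1,0).
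$$
For $a\in\Sp^n$ put $v_p(a)=p_0-\vec p\cdot a$. We recall three standard properties.
\begin{itemize}
\item $v_{\gamma p}(\gamma a)=|\gamma'(a)|\,v_p(a)$ for every M\"obius transformation $\gamma$.
\item $\log v_p(a)$ is a Busemann function of $p$, hence $1$-Lipschitz.
\item If $p\to z\in\Sp^n$, then $v_p\to\infty$ uniformly on compact subsets of $\Sp^n\setminus\{z\}$.
\end{itemize}

\begin{theorem}\label{Thm:filling}
Let $(M^n,g)$ be a closed locally conformally flat manifold with $A\in\U_q$ everywhere, where $1\le q\le n-1$. Then it has a hyperbolic filling of index at most $q-1$.
\end{theorem}

\begin{proof}
By Lemma \ref{Lem:cones} and Theorem \ref{Thm:injective}, $\Phi$ is injective. We identify $\tilde M$ with its image $\Omega$, so that $g=v^{-2}g_{\Sp}$ on $\Omega$. The group $\Gamma$ acts properly discontinuously on $\Omega$. It is therefore discrete, its limit set is disjoint from $\Omega$, and it acts properly on $\Hh^{n+1}\cup\Omega$ (see \cite[Chapter 12]{Rat}). Fix a compact set $K\subset\Omega$ with $\Gamma K=\Omega$. Define
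$$
U(p,a)=\frac{v(a)}{v_p(a)},\qquad u(p)=\sup_{a\in\Omega}U(p,a).
$$
Then $U(\gamma p,\gamma a)=U(p,a)$ for $\gamma\in\Gamma$.

\smallskip
\noindent{\bf Step 1}: We study the points where the supremum is attained. As $\gamma$ leaves the finite subsets of $\Gamma$, the points $\gamma^{-1}p$ accumulate only on $\Sp^n\setminus\Omega$. So $U(p,\gamma a)=U(\gamma^{-1}p,a)\to0$ uniformly for $a\in K$. Hence the supremum is a maximum. The function $u$ is $\Gamma$-invariant, and $\log u$ is $1$-Lipschitz.

Fix $p$ and a maximum point $a$. After composing $\Phi$ with a M\"obius transformation we may assume that $p=o$. Then $v_o\equiv1$, and $v$ attains its maximum $u(p)$ at $a$. Let $B=-v^{-1}\nabla^2v\ge0$ at $a$, computed in the round metric. By \eqref{Equ:change}, $A=\frac12g_{\Sp}-B$ at $a$. So the eigenvalues of $B$ with respect to $g_{\Sp}$ are
\begin{equation}\label{Equ:b}
b_i=\frac{s-\lambda_i}{2s},\qquad\text{where }s=\frac{u(p)^2}2 .
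\end{equation}
In particular $s\ge\lambda_n$, and $1/b_i-1=\kappa_i(s)$. It follows that
\begin{equation}\label{Equ:u-lower}
u^2\ge2\min_M\lambda_n>0\quad\text{on }\Hh^{n+1}.
\end{equation}

\smallskip
\noindent{\bf Step 2}: We prove convex cocompactness. Let $D$ be the set of points $p$ for which $U(p,\cdot)$ has a maximum point in $K$. Then $\Gamma D=\Hh^{n+1}$. If $p_j\in D$ converged to a point of $\Sp^n\setminus\Omega$, then $u(p_j)=\max_KU(p_j,\cdot)\to0$, contrary to \eqref{Equ:u-lower}. So $D\cup K$ has compact closure in $\Hh^{n+1}\cup\Omega$, and $(\Hh^{n+1}\cup\Omega)/\Gamma$ is compact.

Let $\Omega(\Gamma)\supset\Omega$ be the domain of discontinuity. The compact set just found is open and closed in the connected space $(\Hh^{n+1}\cup\Omega(\Gamma))/\Gamma$. Hence $\Omega=\Omega(\Gamma)$.

\smallskip
\noindent{\bf Step 3}: We claim that near each point $p$ there is a smooth function $f\le u^q$ such that $f(p)=u(p)^q$ and $\nabla^2f(p)$ is $q$-positive.

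Normalize as in Step 1, and put $L=(B+\varepsilon I)^{-1}$ on $a^\perp$. Write the points near $o$ as $p'=\exp_o(\tau a+z)$, with $\tau\in\R$ and $z\in a^\perp$. Let $a'=\exp_a(Lz)\in\Sp^n$, and define
$$
\ell(\tau,z)=\log U(p',a')\le\log u(p').
$$
Equality holds at $o$. Up to terms of third order,
$$
v_{p'}(a')=1-\tau+\tfrac12(\tau^2+|z|^2)-z\cdot Lz,\qquad
\log v(a')=\log v(a)-\tfrac12Lz\cdot BLz .
$$
Therefore, up to terms of third order,
$$
\ell=\log u(o)+\tau+\tfrac12\,z\cdot(2L-I-LBL)z .
$$
Since $LBL\le L$, the function $f=e^{q\ell}$ satisfies
$$
\frac{\nabla^2f}{qf}\ge q\,d\tau^2\oplus(L-I)\quad\text{at }o .
$$
The eigenvalues of the right side are $q$ and the numbers $(b_i+\varepsilon)^{-1}-1>-1$. Any $q$ eigenvalues that include the first one have positive sum. By \eqref{Equ:b}, the other eigenvalues increase to $\kappa_i(s)$ as $\varepsilon\to0$. Since $A\in\U_q$, any $q$ of them have positive sum when $\varepsilon$ is small. This proves the claim.

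\smallskip
\noindent{\bf Step 4}: We smooth $u^q$, as in \cite{Wu87}. Let $\Gamma_0\subset\Gamma$ be torsion-free of finite index. Then $\overline W=(\Hh^{n+1}\cup\Omega)/\Gamma_0$ is a compact manifold with boundary, and $u$ descends to its interior $W$. Let $\rho$ be a smooth defining function for the boundary. In upper half-space charts one finds
$$
\nabla^2(1/\rho)=\rho^{-1}(g_{\Hh}+O(\rho)).
$$
Choose $\rho_0$ so that $1/\rho$ is strictly convex and has no critical point on $\{0<\rho\le\rho_0\}$. Then $W_1=\{\rho\ge\rho_0/2\}$ is diffeomorphic to $\overline W$.

For $p\in W_1$ take $f$ from Step 3. On a small closed ball $B_p$ of radius $r_p$ about $p$, put
$$
f_p=f+\varepsilon_p\big(r_p^2/4-d(p,\cdot)^2\big).
$$
For small $r_p$ and $\varepsilon_p$, the Hessian of $f_p$ is $q$-positive on $B_p$. Also $f_p>u^q$ at $p$, and $f_p<u^q$ on $\partial B_p$. Finitely many of the open sets $\{f_p>u^q\}$ cover $W_1$. Denote the corresponding functions and balls by $f_j$ and $B_j$.

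Let $m_\eta$ be the regularized maximum of \cite[Lemma I.5.18]{Dem}. It is smooth, convex and nondecreasing in each variable, and its first partial derivatives add up to $1$. It ignores any variable that lies more than $2\eta$ below the maximum. For small $\eta$, the function
$$
\Psi_0(p)=m_\eta\big(f_j(p):\ p\in B_j\big)
$$
is smooth near $W_1$, because $f_j$ is ignored near $\partial B_j$. Its Hessian is a convex combination of the $\nabla^2f_j$ plus a nonnegative form, so it is $q$-positive.

Choose constants $\alpha>0$ and $\beta$ such that $\alpha/\rho-\beta<\Psi_0-1$ on $\{\rho=\rho_0\}$ and $\alpha/\rho-\beta>\Psi_0+1$ on $\partial W_1$. Put $\Psi=m_{1/4}(\Psi_0,\alpha/\rho-\beta)$ where $\rho\le\rho_0$, and $\Psi=\Psi_0$ elsewhere. Then $\Psi$ is smooth on $W_1$, has $q$-positive Hessian, and equals $\alpha/\rho-\beta$ near $\partial W_1$. After a $C^2$-small perturbation in the interior, it is a Morse function with the same properties. A $q$-positive form has at most $q-1$ negative eigenvalues. So all critical points have index at most $q-1$, and $\Psi$ attains its maximum exactly on $\partial W_1$. Morse theory gives the handle decomposition.
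\end{proof}

Theorem \ref{Thm:handles} follows at once from Proposition \ref{Prop:borderline} and Theorem \ref{Thm:filling}.

\subsection{Conformal metrics of negative Ricci curvature}\label{Subsec:ricci}

To prove Theorem \ref{Thm:trichotomy} we give the largest Ricci eigenvalue a constant sign by a conformal change. The corresponding problem for the smallest eigenvalue was studied by Guan and Wang \cite{GW07}. Conformal flatness is not needed for this.

For a unit vector $e\in TM$ put
$$
L_e\phi=\Delta\phi+(n-2)\nabla^2\phi(e,e),
$$
$$
f[\phi](e)=(n-2)\big(|d\phi|^2-d\phi(e)^2\big)-Ric(e,e).
$$
Then $-Ric[e^{2\phi}g](e,e)=L_e\phi+f[\phi](e)$. The operators $L_e$ are uniformly elliptic. We use two standard facts on a closed manifold, in which $\alpha,\beta\in(0,1)$ and $C$ depend only on $(M,g)$.

\smallskip
\noindent(E1) If $\phi\in C^2(M)$ satisfies $\min_eL_e\phi\le C_1$ and $\max_eL_e\phi\ge-C_1$ everywhere, then
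$$
\|\phi-\min\phi\|_{C^\beta}\le CC_1 .
$$
Indeed, $\phi$ solves a uniformly elliptic linear equation with measurable coefficients and right side bounded by $C_1$. One applies the Krylov--Safonov Harnack inequality and H\"older estimate \cite[Chapter 9]{GT} to $\phi-\min\phi$ on a finite cover by balls.

\smallskip
\noindent(E2) Let $f$ be a $C^\alpha$ function on the unit tangent bundle, and let $0<\varepsilon\le1$. The Bellman equation
$$
\min_e\big(L_e\phi+f(e)\big)=\varepsilon\phi
$$
has a unique solution $\phi\in C^{2,\alpha}(M)$, and $\|\phi\|_{C^{2,\alpha}}\le C(\|\phi\|_{C^0}+\|f\|_{C^\alpha})$. Existence comes from Perron's method \cite{CIL}. The regularity and the estimate are the Evans--Krylov theorem with H\"older data \cite{Saf}, \cite[Theorem 8.1]{CC}. By the maximum principle, solutions with data $f$ and $f'$ satisfy $\varepsilon\|\phi-\phi'\|_{C^0}\le\|f-f'\|_{C^0}$.

\begin{proposition}\label{Prop:eigenvalue}
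On a closed Riemannian manifold $(M^n,g)$ there are $\phi\in C^{2,\alpha}(M)$ and $c\in\R$ such that the largest eigenvalue of $Ric[e^{2\phi}g]$ with respect to $g$ equals $-c$ everywhere.
\end{proposition}

\begin{proof}
Suppose that $\phi\in C^{2,\alpha}$ solves
\begin{equation}\label{Equ:approx}
\min_e\big(L_e\phi+tf[\phi](e)\big)=\varepsilon\phi
\end{equation}
with $0\le t\le1$ and $0<\varepsilon\le1$. Let $C_0=\max|Ric|$. Evaluating at the extrema of $\phi$ gives $|\varepsilon\phi|\le C_0$. Since $f[\phi]\ge-C_0$, we have $\min_eL_e\phi\le2C_0$. Taking $e$ parallel to $\nabla\phi$ makes the gradient term vanish, so $\max_eL_e\phi\ge-2C_0$. By (E1), $\tilde\phi=\phi-\min\phi$ is bounded in $C^\beta$, independently of $t$ and $\varepsilon$.

Now apply the estimate in (E2) to $\tilde\phi$, with data $tf[\phi]-\varepsilon\min\phi$. Interpolating between $C^\beta$ and $C^{2,\alpha}$, we get
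$$
\|\tilde\phi\|_{C^{2,\alpha}}\le C\big(1+\|\tilde\phi\|_{C^1}\|\tilde\phi\|_{C^{1,\alpha}}\big)
\le C\big(1+\|\tilde\phi\|_{C^{2,\alpha}}^{\vartheta}\big),
\qquad\vartheta=\frac{2+\alpha-2\beta}{2+\alpha-\beta}<1 .
$$
So $\tilde\phi$ is bounded in $C^{2,\alpha}$, independently of $t$ and $\varepsilon$.

For fixed $\varepsilon$, let $\mathcal S\psi$ be the solution in (E2) with data $f[\psi]$. Then $\mathcal S$ is a continuous compact map of $C^{1,\alpha}(M)$ to itself. Solutions of $\phi=t\mathcal S\phi$ satisfy \eqref{Equ:approx}, so they form a bounded set. The Leray--Schauder theorem \cite[Theorem 11.3]{GT} gives a solution $\phi_\varepsilon$ of \eqref{Equ:approx} with $t=1$. Along a sequence $\varepsilon\to0$, the functions $\phi_\varepsilon-\min\phi_\varepsilon$ converge in $C^2$ to some $\phi\in C^{2,\alpha}$, and $\varepsilon\phi_\varepsilon$ converges to a constant $c$. In the limit, $\min_e(L_e\phi+f[\phi](e))=c$.
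\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:trichotomy}]
Let $\bar g=e^{2\phi}g$ and $c$ be given by Proposition \ref{Prop:eigenvalue}. If $c>0$, a smooth approximation of $\phi$ gives (1).

If $c\le0$, then $G_{n-1}\ge0$ for $\bar g$, and we apply Proposition \ref{Prop:borderline}. In case (a), Theorem \ref{Thm:filling} gives (3). In case (b) we have $c=0$, and the largest eigenvalue of $Ric[\bar g]$ is simple on $\{\mu>0\}$. There the equation for $\phi$ is smooth and elliptic near the $2$-jets of $\phi$. So $\phi$ is smooth on $\{\mu>0\}$ by Schauder theory, and the last part of Proposition \ref{Prop:borderline} gives (2).
\end{proof}

\section{Vanishing of topology}\label{Sec:topology}

\subsection{On homotopy and homology groups}

\begin{corollary}\label{Cor:topology}
Suppose that $(M^n,g)$ has a hyperbolic filling of index at most $q-1$, where $1\le q\le n-1$. Let $\Gamma_0$ be as in Definition \ref{Def:filling}, and put $M_0=\Omega/\Gamma_0$.
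\begin{enumerate}
\item $\pi_j(M)=0$ for $2\le j\le n-q$.
\item $H_j(M_0;\mathbb Z)=0$ for $q\le j\le n-q$.
\item $\Gamma_0$ has a finite classifying complex of dimension at most $q-1$. The limit set $\Sp^n\setminus\Omega$ has topological dimension at most $q-2$.
\item If $q\le2$, a finite cover of $M$ is diffeomorphic to $\Sp^n$ or to a connected sum of copies of $\Sp^1\times\Sp^{n-1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The manifold $\overline W$ is aspherical, with fundamental group $\Gamma_0$. It is homotopy equivalent to a finite complex of dimension at most $q-1$. Dually, it is obtained from $M_0\times[0,1]$ by attaching handles of index at least $n+2-q$. So the inclusion $M_0\subset\overline W$ induces isomorphisms on $\pi_j$ and on $H_j$ for $j\le n-q$. This proves (1), (2) and the first part of (3).

The limit set is the Gromov boundary of the hyperbolic group $\Gamma_0$. Its dimension is one less than the cohomological dimension of $\Gamma_0$, by \cite{BM91}. For (4), take $\Gamma_0$ orientation preserving. Then $\overline W$ is a ball with orientable $1$-handles attached.
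\end{proof}

Together with Theorem \ref{Thm:trichotomy}, this shows that on many manifolds every flat conformal structure contains a metric of negative Ricci curvature.

\begin{corollary}
Let $M^n$ be a closed manifold. Suppose that $M$ is aspherical, or that $n=3$ and no finite cover of $M$ is $\Sp^3$ or a connected sum of copies of $\Sp^1\times\Sp^2$. Then every locally conformally flat metric on $M$ is conformal to a metric of negative Ricci curvature, or to one covered by $\R^n$ or $\Hh^{n-1}\times\R$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{Cor:topology} with $q=n-1$. Its parts (3) and (4) exclude the third alternative of Theorem \ref{Thm:trichotomy} in the two cases.
\end{proof}

\subsection{On convex curvature conditions}

\begin{proof}[Proof of Theorem \ref{Thm:cones}]
Let $q=q(\mathcal C)$. By \eqref{Equ:cone}, $1\le q\le\lceil n/2\rceil\le n-1$. By Lemma \ref{Lem:cones}, $G_q>0$ and so $A\in\U_q$. Theorem \ref{Thm:filling} and Corollary \ref{Cor:topology} give the two conclusions.

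For optimality, let $N^{q-1}$ be a point if $q=1$, a circle if $q=2$, and a closed hyperbolic manifold otherwise. The Schouten eigenvalues of $N\times\Sp^{n-q+1}$ are $\frac12\ee_{q-1}\in\mathcal C$. Its fundamental group has cohomological dimension $q-1$, and $\pi_{n-q+1}\ne0$.
\end{proof}

If the eigenvalues lie only in $\overline{\mathcal C}$, then $G_{q(\mathcal C)}\ge0$, and Theorem \ref{Thm:handles} gives the same conclusions with its two exceptions. We close with the cones mentioned in the introduction.

The intermediate Schouten curvature of \cite{LMQZ} is $A^{(p)}=(p-2)A+(\operatorname{tr}A)g$. For $2\le p\le n$, the cone of its positivity has $q(\mathcal C)=\lceil\frac{n-p}2\rceil+1$. The vanishing of Betti numbers and homotopy groups proved there thus comes from a handle decomposition, and it extends to the integral homology of $M_0$.

For the cone $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}$ we use
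$$
\sigma_2(\ee_q)=\frac{(n-2q)^2-n}2,\qquad
\sigma_j(\ee_2)=\binom nj\frac{(n-2j)^2-n}{n(n-1)} .
$$
The first formula gives $q(\Gamma_2^+)=\lceil\frac{n-\sqrt n}2\rceil$. The second shows that $q(\Gamma_k^+)\le2$ exactly when $k\ge\frac{n-\sqrt n}2$. In that range, every closed locally conformally flat manifold with $A\in\Gamma_k^+$ is finitely covered by $\Sp^n$ or by a connected sum of copies of $\Sp^1\times\Sp^{n-1}$. For smaller $k$, the product of a closed hyperbolic surface with $\Sp^{n-2}$ shows that this fails.

\end{document}
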